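# Operator Convex Functions of Several Variables and Nonlocal Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the theorems of Löwner and Kraus have no counterpart for convex functions of three or more variables applied to operators on separate Hilbert spaces, the setting of Lieb's concavity theorem. We show that the quantum value of every two-player game is, to any prescribed accuracy, the threshold at which an explicit family of rational functions of three variables becomes operator convex. Using the theorem MIP* = RE, we deduce that operator convexity of rational functions is undecidable, and that it does not imply convexity on commuting von Neumann algebras. We also characterize the operator convex polynomials in any number of variables.

## 1 Introduction

Two years after Löwner [17] described the functions that preserve the order of self-adjoint matrices, Kraus [15] studied the functions $f$ on an interval that satisfy

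$$f(\theta S+(1-\theta)S')\le \theta f(S)+(1-\theta)f(S'),\qquad 0\le\theta\le1, \tag{1.1}$$

for all self-adjoint matrices $S,S'$ with spectra in the interval. Such functions are called operator convex.

There are two classical ways to carry this theory to $d$ variables. One applies $f$ to $d$ commuting operators on a single space. The other, which goes back to Korányi [14], applies $f$ to operators on $d$ separate spaces and produces an operator on their tensor product. Agler, McCarthy and Young [1] found a Löwner theorem for the first. The second is the setting of the best known convexity theorems in several variables, those of Lieb [16] and Ando [3], but no description of its convex functions has been found.

The goal of this paper is to show that, for $d\ge3$, no description of the classical kind exists. To say what this means, we first recall what the known theorems provide.

### 1.1 Dimension one

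**Theorem 1.1** (Kraus; Bendat and Sherman [5]). *A function $f$ is operator convex on $(-1,1)$ if and only if there is a finite positive measure $\mu$ on $[-1,1]$ such that*
$$f(x)=f(0)+f'(0)x+\int\frac{x^2}{1-sx}\,d\mu(s).$$

Three features of this theorem concern us.

(a) Every operator convex function has a certificate, the measure $\mu$, from which its convexity is evident. If $f$ is rational, the certificate is finite.

(b) One can decide whether a given rational function is operator convex.

(c) Matrices suffice: if (1.1) holds for matrices, it holds in every von Neumann algebra.

### 1.2 Commuting tuples and free variables

The same features appear in [1]. There, a function is shown to be locally monotone on commuting $d$-tuples of matrices of all sizes exactly when it extends to the Löwner class, and it is then locally monotone on commuting operators too. The certificate is a $d$-tuple of positive kernels. For a rational function the kernels can be taken of finite rank (see [1, Section 9]), while a failure of monotonicity shows up at finitely many points. So membership is decidable, for every $d$.

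Convex functions of free noncommuting variables also have realization formulas that certify their convexity [11, 19].

### 1.3 Tensor products

**Definition 1.2.** A *frame* is a $d$-tuple $(\mathfrak A^1,\dots,\mathfrak A^d)$ of pairwise commuting von Neumann algebras on a Hilbert space $\mathcal H$. It is a *matrix frame* if $\mathcal H=\mathcal H^1\otimes\dots\otimes\mathcal H^d$ is finite dimensional and $\mathfrak A^r$ consists of all operators acting on the $r$-th factor.

**Definition 1.3.** A continuous function $f:(-1,1)^d\to\mathbb R$ is *convex on a frame* if (1.1) holds for all $d$-tuples $S,S'$ whose $r$-th entries are self-adjoint elements of $\mathfrak A^r$ with spectra in $(-1,1)$. We say $f$ is *operator convex* if it is convex on every matrix frame, and *$W^*$-convex* if it is convex on every frame.

An affine change of variables replaces the cube by any bounded box. In this language, Lieb's theorem says that $-x^py^q$ is operator convex for $x,y>0$ when $p,q\ge0$ and $p+q\le1$. Ando proved that $1/(xy)$ is operator convex there too.

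The class was studied by Aujla [4] and by Hansen [9], who gave a sufficient condition for membership in terms of generalized Hessians. Hansen's notion of operator monotonicity in several variables [10] is designed to correspond to this notion of convexity.

Let $\mathcal R^d$ be the set of rational functions of $d$ variables with rational coefficients and no poles on $[-1,1]^d$. A two-player game $G$ has a quantum value $\omega^*(G)$ and a commuting operator value $\omega^{co}(G)$; we recall the definitions in Section 3. Our main result, proved in Section 4, says that operator convexity can measure both.

**Theorem 1.4.** *Given a game $G$ and a rational $\varepsilon>0$, one can compute a function $f(t,x,y)$ in $\mathcal R^3$ with the following properties.*

*(i) The function $f+\lambda t^2$ is operator convex if $\lambda\ge\omega^*(G)+\varepsilon$, and is not if $\lambda\le\omega^*(G)-\varepsilon$.*

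*(ii) The function $f+\lambda t^2$ is $W^*$-convex if $\lambda\ge\omega^{co}(G)+\varepsilon$, and is not if $\lambda\le\omega^{co}(G)-\varepsilon$.*

*In the cases where convexity fails, it fails with $t$ a scalar.*

In Section 5 we combine this with the theorem of Ji, Natarajan, Vidick, Wright and Yuen [12] to show that all of (a), (b) and (c) fail.

**Theorem 1.5.** *Let $d\ge3$. No algorithm decides whether a function in $\mathcal R^d$ is operator convex. The operator convex functions in $\mathcal R^d$ are not even recursively enumerable, so no system of finite, checkable certificates characterizes them. There is no computable bound on the size of the matrices needed to detect a failure of convexity.*

**Theorem 1.6.** *Let $d\ge3$. There is a function in $\mathcal R^d$ that is operator convex but not $W^*$-convex.*

Theorem 1.6 also rules out the usual infinite certificates. An identity that writes the second derivative of $f$ as a sum or integral of squares, using only that operators attached to different variables commute, proves $W^*$-convexity. So it cannot apply to the function in Theorem 1.6. Nor can that function be a locally uniform limit of functions to which such identities apply.

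The poles are necessary. We prove the following in Section 6.

**Theorem 1.7.** *For a real polynomial $f$ in $d$ variables, the following are equivalent.*

*(i) The function $f$ is operator convex.*

*(ii) The function $f$ is $W^*$-convex.*

*(iii) The function $f$ is convex on $(-1,1)^d$ in the ordinary sense, and each of its monomials has all exponents at most $2$, with at most one equal to $2$.*

We do not settle the case $d=2$ of Theorems 1.5 and 1.6, which is the case of Lieb's theorem itself.

### 1.4 The method, and earlier work

A game requires many noncommuting measurements for each player, while $f$ accepts one operator from each. We store both a question and an answer in an eigenvalue of that operator. The difficulty is to force the question to be independent of everything the other player holds.

We do this with the convex functions $(N+\gamma t)^2/(x+p+1)$. Their second derivatives are perfect squares. When the squares are small, the perturbation acts like the rank-one perturbations of classical spectral theory, and this fixes the Cauchy transform of the spectral measure at prescribed points, whatever the other player does.

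Some ingredients are borrowed. Placing a positivity problem inside a Hessian, and adding a convex term to absorb the remainder, is the method used by Ahmadi, Olshevsky, Parrilo and Tsitsiklis [2] to prove that convexity of quartics is NP-hard. Lemma 3.1 is a form of a theorem of Bures [6] and Uhlmann [21]. Its use in Lemma 3.2 is familiar from quantum interactive proofs [13].

The closest undecidability result we know is that of Mehta, Slofstra and Zhao [18], on positivity in tensor products of free algebras. There each tensor factor carries many noncommuting variables and the polynomial is arbitrary. Here the positive element must be the second derivative of an ordinary function of three real variables. For earlier undecidability results about games, see [8].

## 2 Some Notation

Until Section 6 we take $d=3$ and call the variables $t,x,y$.

A *configuration* consists of a frame $(\mathfrak T,\mathfrak A,\mathfrak B)$ on $\mathcal H$, a vector $\xi\in\mathcal H$, and self-adjoint operators
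$$\Theta,T\in\mathfrak T,\qquad A,H\in\mathfrak A,\qquad B,K\in\mathfrak B,$$
where $\Theta,A,B$ have spectra in $(-1,1)$. It is a *matrix configuration* if the frame is a matrix frame. For $f\in\mathcal R^3$, put
$$\mathcal D(f)=\frac12\frac{d^2}{ds^2}\Big|_{s=0}\big\langle f(\Theta+sT,\,A+sH,\,B+sK)\,\xi,\xi\big\rangle .$$
Then $f$ is $W^*$-convex if and only if $\mathcal D(f)\ge0$ for every configuration. It is operator convex if and only if this holds for every matrix configuration.

For integers $p\ge1$, let
$$a_p(x)=\frac1{x+p+1}.$$
On $[-1,1]$ we have $\frac1{p+2}\le a_p\le1$ and $|a_p'|\le1$. Given a configuration, we write $a_p$ for $a_p(A)$ and $b_p$ for $a_p(B)$, and set
$$\eta=T\xi,\qquad u_p=Ha_p\xi,\qquad v_p=Kb_p\xi .$$
Note that $\mathcal D(t^2)=\|\eta\|^2$.

**Lemma 2.1.** *(i) For real $N$ and $\gamma$,*
$$\mathcal D\big((N+\gamma t)^2a_p(x)\big)=\big\|a_p^{1/2}\big(\gamma\eta-(N+\gamma\Theta)u_p\big)\big\|^2 .$$
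*In particular $\mathcal D(a_p(x))=\|a_p^{1/2}u_p\|^2$. The same formulas hold with $y,b_p,v_p$ in place of $x,a_p,u_p$.*

*(ii) Let $q(x,y)=\sum_{p,r\le R}c_{pr}a_p(x)a_r(y)$ with real $c_{pr}$. Let $c=\sum|c_{pr}|$ and $\rho^2=\sum_{p\le R}(\|u_p\|^2+\|v_p\|^2)$. Then*
$$\big|\mathcal D(t^2q)-\langle q(A,B)\eta,\eta\rangle\big|\le\|\Theta\|\,\big(4c\rho\|\eta\|+3c\rho^2\big).$$

*Proof:* We use the expansion
$$a_p(A+sH)=a_p-s\,a_pHa_p+s^2a_pHa_pHa_p+O(s^3).$$

(i) Let $\ell=N+\gamma\Theta$. The coefficient of $s^2$ in $(\ell+s\gamma T)^2a_p(A+sH)$ is
$$\gamma^2T^2a_p-\gamma(\ell T+T\ell)a_pHa_p+\ell^2a_pHa_pHa_p .$$
Since $\ell$ and $T$ commute with $A$ and $H$, this equals $Z^*a_pZ$, where $Z=\gamma T-\ell Ha_p$.

(ii) Write $q(A+sH,B+sK)=q(A,B)+sq_1+s^2q_2+O(s^3)$. The operators $q_1,q_2$ are self-adjoint and commute with $\Theta$ and $T$. Hence
$$\mathcal D(t^2q)=\langle q(A,B)\eta,\eta\rangle+2\,\mathrm{Re}\,\langle\Theta q_1\xi,\eta\rangle+\langle\Theta^2q_2\xi,\xi\rangle .$$
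Now $q_1\xi=-\sum c_{pr}a_pb_r(u_p+v_r)$, which has norm at most $2c\rho$. Also
$$\langle\Theta^2q_2\xi,\xi\rangle=\sum c_{pr}\Big(\langle\Theta^2a_pb_ru_p,u_p\rangle+\langle\Theta^2a_pb_rv_r,u_p\rangle+\langle\Theta^2a_pb_rv_r,v_r\rangle\Big),$$
which has modulus at most $3c\rho^2\|\Theta\|^2$. As $\|\Theta\|<1$, the estimate follows. $\square$

## 3 Games

A *game* $G$ with $n$ questions and $m$ answers is an array of rational numbers
$$g(i,\alpha,j,\beta)\ge0,\qquad 1\le i,j\le n,\quad 1\le\alpha,\beta\le m,$$
such that $\sum_{i,j}\max_{\alpha,\beta}g(i,\alpha,j,\beta)\le1$. In the usual description, $g$ is the probability of the questions $(i,j)$ multiplied by the indicator that the answers $(\alpha,\beta)$ win.

A *strategy* consists of a unit vector $\zeta$ in a Hilbert space $\mathcal K$ and positive operators $E_{i\alpha},F_{j\beta}$ on $\mathcal K$. Each $E_{i\alpha}$ must commute with each $F_{j\beta}$, and $\sum_\alpha E_{i\alpha}=\sum_\beta F_{j\beta}=1$ for all $i,j$. The *value* of the strategy is
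$$\sum g(i,\alpha,j,\beta)\,\langle E_{i\alpha}F_{j\beta}\zeta,\zeta\rangle\in[0,1].$$

It is a *tensor strategy* if $\mathcal K=\mathcal K^1\otimes\mathcal K^2$ is finite dimensional, with the $E_{i\alpha}$ acting on the first factor and the $F_{j\beta}$ on the second. The supremum of the values of all strategies is $\omega^{co}(G)$. The supremum over tensor strategies is $\omega^*(G)$.

**Lemma 3.1.** *Let $\mathfrak M$ be a von Neumann algebra on $\mathcal H$, and let $u,v\in\mathcal H$ satisfy*
$$|\langle Yu,u\rangle-\langle Yv,v\rangle|\le\tau\|Y\|\qquad\forall\,Y\in\mathfrak M'.$$
*Then there is a contraction $V\in\mathfrak M$ with $\|Vu-v\|\le\sqrt\tau$.*

*Proof:* Let $\phi_u,\phi_v$ be the two vector functionals on $\mathfrak M'$. By the Jordan decomposition, $\phi_u-\phi_v=\chi_+-\chi_-$, where $\chi_\pm$ are positive functionals of norm at most $\tau$. Let $(\pi,w)$ be the GNS representation and cyclic vector of
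$$\psi=\phi_u+\chi_-=\phi_v+\chi_+ .$$
Since $\psi$ dominates $\phi_u$ and $\phi_v$, the maps $C_u:\pi(Y)w\mapsto Yu$ and $C_v:\pi(Y)w\mapsto Yv$ extend to contractions. Both intertwine $\pi(Y)$ with $Y$. So $V=C_vC_u^*$ is a contraction in $\mathfrak M''=\mathfrak M$.

Finally, $Vu-v=C_v(C_u^*C_u-1)w$, and
$$\|(1-C_u^*C_u)w\|^2\le\langle(1-C_u^*C_u)w,w\rangle=\chi_-(1)\le\tau.\qquad\square$$

The next lemma concerns players who choose their own questions. If each question is nearly independent of the other side, they gain almost nothing.

**Lemma 3.2.** *Let $\mathfrak M,\mathfrak N$ be commuting von Neumann algebras. Let $P_{i\alpha}\in\mathfrak M$ and $Q_{j\beta}\in\mathfrak N$ be projections with $\sum_{i,\alpha}P_{i\alpha}=\sum_{j,\beta}Q_{j\beta}=1$. Put $P_i=\sum_\alpha P_{i\alpha}$ and $Q_j=\sum_\beta Q_{j\beta}$. Suppose $\eta$ is a unit vector such that, for all $i$ and $j$,*
$$\begin{aligned}|\langle Y(P_i-P_1)\eta,\eta\rangle|&\le\tau\|Y\|\qquad\forall\,Y\in\mathfrak M',\\ |\langle Y(Q_j-Q_1)\eta,\eta\rangle|&\le\tau\|Y\|\qquad\forall\,Y\in\mathfrak N'.\end{aligned}\tag{3.1}$$
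*Let $\omega$ be the supremum of the values of strategies with $E_{i\alpha}\in\mathfrak M$ and $F_{j\beta}\in\mathfrak N$. Then*
$$n^2\sum g(i,\alpha,j,\beta)\langle P_{i\alpha}Q_{j\beta}\eta,\eta\rangle\le\omega+6n^2\sqrt\tau .$$

*Proof:* The left-hand side is at most $n^2$, so we can assume $\tau\le1$. By Lemma 3.1 there are contractions $V_i\in\mathfrak M$ and $W_j\in\mathfrak N$ with
$$\|V_iP_1\eta-P_i\eta\|\le\sqrt\tau,\qquad\|W_jQ_1\eta-Q_j\eta\|\le\sqrt\tau .$$
Let $\eta_{ij}=P_iQ_j\eta$ and $\zeta=\eta_{11}$. Then
$$\eta_{ij}-V_iW_j\zeta=Q_j(P_i\eta-V_iP_1\eta)+V_iP_1(Q_j\eta-W_jQ_1\eta),$$
and this has norm at most $2\sqrt\tau$.

Let $G_{ij}=\sum_{\alpha,\beta}g(i,\alpha,j,\beta)P_{i\alpha}Q_{j\beta}$, so that $\sum\|G_{ij}\|\le1$. As $\langle G_{ij}\eta,\eta\rangle=\langle G_{ij}\eta_{ij},\eta_{ij}\rangle$, we get
$$\sum_{i,j}\langle G_{ij}\eta,\eta\rangle\le\sum g(i,\alpha,j,\beta)\langle E_{i\alpha}F_{j\beta}\zeta,\zeta\rangle+4\sqrt\tau,\tag{3.2}$$
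where $E_{i\alpha}=V_i^*P_{i\alpha}V_i$ and $F_{j\beta}=W_j^*Q_{j\beta}W_j$.

We have $\sum_\alpha E_{i\alpha}\le1$ and $\sum_\beta F_{j\beta}\le1$. Adding the deficits to $E_{i1}$ and $F_{j1}$ can only increase the right-hand side of (3.2), since $g\ge0$. So that side is at most $\omega\|\zeta\|^2+4\sqrt\tau$.

Taking $Y=Q_j$ and then $Y=P_1$ in (3.1) gives $\|\zeta\|^2\le\|\eta_{ij}\|^2+2\tau$. Summing over $i$ and $j$ gives $n^2\|\zeta\|^2\le1+2n^2\tau$. As $\omega\le1$ and $\tau\le\sqrt\tau$, the lemma follows. $\square$

## 4 The function of a game

### 4.1 Construction

Fix $G$ and $\varepsilon$, and let $\kappa=\varepsilon/6$. We make the following choices, in order. All the constants are rational.

**The questions.** For $1\le i,p\le n$, let
$$x_i=\frac i{n+1},\qquad\gamma_p=\frac1n\sum_{i=1}^na_p(x_i)\in(0,1].$$
The Cauchy matrix $[a_p(x_i)]$ is invertible. So there are numbers $\ell_{ip}$ such that $\sum_p\ell_{ip}a_p(x_k)$ is $1$ if $i=k$ and $0$ otherwise. Set
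$$C=\frac4{\gamma_1}\max_i\sum_p|\ell_{ip}|,\qquad\Gamma=\frac{9n^4C}\kappa,\qquad M=\frac{\Gamma^2}\kappa,\qquad L=8(n+2)M .$$

**The answers.** Choose $\delta>0$ so that
$$m\delta<\frac1{2n+2},\qquad\Gamma m\delta\le\kappa,\qquad2nL(m\delta)^2\le\kappa.\tag{4.1}$$
The points $x_{i\alpha}=x_i+\alpha\delta$ lie in $(0,1)$ and are at least $\delta$ apart. Let $\operatorname{dist}(x)$ be the distance from $x$ to this finite set. Partition $[-1,1]$ into intervals $I_{i\alpha}$ on which $x_{i\alpha}$ is a nearest point of the set.

**The payoff.** Let $h_{i\alpha}(x)=\max(0,1-2|x-x_{i\alpha}|/\delta)$, which vanishes off $I_{i\alpha}$. Define
$$q_0(x,y)=M\big(\operatorname{dist}(x)^2+\operatorname{dist}(y)^2\big)-n^2\sum g(i,\alpha,j,\beta)\,h_{i\alpha}(x)h_{j\beta}(y).$$

The functions $a_p$ span a dense subspace of $C[-1,1]$. Indeed, if a measure annihilates all of them, its Cauchy transform is analytic at infinity and vanishes at $-2,-3,\dots$, so the measure is zero. We can therefore choose
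$$q(x,y)=\sum_{p,r\le R}c_{pr}a_p(x)a_r(y)$$
with rational coefficients and $|q-q_0|<\kappa$ on $[-1,1]^2$. Such a $q$ can be found by search, since each candidate can be tested by Tarski's decision procedure [20]. It satisfies
$$q(x_{i\alpha},x_{j\beta})\le-n^2g(i,\alpha,j,\beta)+\kappa,\tag{4.2}$$
and, for $(x,y)\in I_{i\alpha}\times I_{j\beta}$,
$$q(x,y)\ge M\big(\operatorname{dist}(x)^2+\operatorname{dist}(y)^2\big)-n^2g(i,\alpha,j,\beta)-\kappa.\tag{4.3}$$

**The scale.** Let $c=\sum|c_{pr}|$. Choose an integer $N\ge2$ with
$$N\ge(R+2)\Big(3c+\frac{4c^2}\kappa\Big),\qquad N^2\ge\frac{2L}\kappa,\qquad N\ge\frac{2R}\kappa.\tag{4.4}$$

Finally, let $f=f_1+f_2+f_3$, where
$$f_1=L\sum_{p=1}^n(N+\gamma_pt)^2\big(a_p(x)+a_p(y)\big),\qquad f_2=N\sum_{p=1}^R\big(a_p(x)+a_p(y)\big),\qquad f_3=t^2q(x,y).$$

### 4.2 From configurations to strategies

**Proposition 4.1.** *Every configuration satisfies*
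$$\mathcal D(f)\ge-\big(\omega^{co}(G)+6\kappa\big)\|\eta\|^2 .$$
*For matrix configurations, $\omega^{co}(G)$ can be replaced by $\omega^*(G)$.*

*Proof: Step 1.* By Lemma 2.1 and the first inequality in (4.4),
$$\begin{aligned}\mathcal D(f_2+f_3)&\ge\langle q(A,B)\eta,\eta\rangle+\Big(\frac N{R+2}-3c\Big)\rho^2-4c\rho\|\eta\|\\&\ge\langle q(A,B)\eta,\eta\rangle-\kappa\|\eta\|^2 .\end{aligned}\tag{4.5}$$
Since $\mathcal D(f_1)\ge0$, this settles the case $\eta=0$. Otherwise we rescale $\xi$ so that $\|\eta\|=1$.

*Step 2.* For $p\le n$, let
$$e_p=Nu_p-\gamma_p\eta,\qquad\tilde e_p=Nv_p-\gamma_p\eta,\qquad e^2=\sum_{p\le n}\big(\|e_p\|^2+\|\tilde e_p\|^2\big).$$
If $z_p=\gamma_p\eta-(N+\gamma_p\Theta)u_p$, then
$$\Big(1+\frac{\gamma_p}N\Theta\Big)e_p=-z_p-\frac{\gamma_p^2}N\Theta\eta .$$
As $N\ge2$, we get $\|e_p\|\le2\|z_p\|+2/N$, and so $\|z_p\|^2\ge\frac18\|e_p\|^2-N^{-2}$. The same argument applies to $\tilde e_p$. By Lemma 2.1(i) and (4.4),
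$$\mathcal D(f_1)\ge\frac L{n+2}\Big(\frac{e^2}8-\frac{2n}{N^2}\Big)\ge Me^2-\kappa.\tag{4.6}$$

*Step 3.* Let $\mathfrak M$ be the von Neumann algebra generated by $A,H,T$, and let $\mathfrak N$ be the one generated by $B,K,T$. These commute with each other. Let $P_{i\alpha}$ and $Q_{j\beta}$ be the spectral projections of $A$ and $B$ for the intervals $I_{i\alpha}$ and $I_{j\beta}$. Put
$$\sigma^2=e^2+\|\operatorname{dist}(A)\eta\|^2+\|\operatorname{dist}(B)\eta\|^2 .$$
We claim that (3.1) holds with $\tau=C(2\sigma+m\delta)$.

Let $Y$ be a contraction in $\mathfrak M'$. The operator $H$ is self-adjoint and commutes with $Y$ and $T$, while $T$ commutes with $Y$ and $A$. Therefore
$$\langle Ya_1\eta,u_p\rangle=\langle Ya_1T\xi,Ha_p\xi\rangle=\langle YHa_1\xi,a_pT\xi\rangle=\langle Yu_1,a_p\eta\rangle .$$
Multiply by $N$ and substitute $Nu_p=\gamma_p\eta+e_p$. This gives
$$\big|\gamma_1\langle Ya_p\eta,\eta\rangle-\gamma_p\langle Ya_1\eta,\eta\rangle\big|\le\|e_1\|+\|e_p\|\le2e.\tag{4.7}$$

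Let $\phi_i=\langle YP_i\eta,\eta\rangle$ and $w_p=\sum_ia_p(x_i)\phi_i$. For $x\in I_{i\alpha}$ we have $|a_p(x)-a_p(x_i)|\le\operatorname{dist}(x)+m\delta$. Hence
$$|w_p-\langle Ya_p\eta,\eta\rangle|\le\|\operatorname{dist}(A)\eta\|+m\delta .$$
Together with (4.7), this yields
$$|\gamma_1w_p-\gamma_pw_1|\le2(2\sigma+m\delta).$$

Now $\phi_i=\sum_p\ell_{ip}w_p$, and $\sum_p\ell_{ip}\gamma_p=1/n$ for every $i$. So
$$\phi_i-\frac{w_1}{n\gamma_1}=\frac1{\gamma_1}\sum_p\ell_{ip}(\gamma_1w_p-\gamma_pw_1),$$
and the right-hand side has modulus at most $\tau/2$. Thus $|\phi_i-\phi_1|\le\tau$, which is the first line of (3.1). The second line is proved in the same way, using $B$, $K$ and $\tilde e_p$.

*Step 4.* Let $\omega$ be as in Lemma 3.2. Combining that lemma with (4.3), (4.5) and (4.6), we get
$$\mathcal D(f)\ge M\sigma^2-6n^2\sqrt\tau-\omega-3\kappa .$$
By the arithmetic-geometric mean inequality and (4.1),
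$$6n^2\sqrt\tau\le\kappa+\frac{9n^4\tau}\kappa=\kappa+2\Gamma\sigma+\Gamma m\delta\le2\kappa+2\Gamma\sigma .$$
Since $M\sigma^2-2\Gamma\sigma\ge-\Gamma^2/M=-\kappa$, we conclude that $\mathcal D(f)\ge-\omega-6\kappa$.

We always have $\omega\le\omega^{co}(G)$. For a matrix configuration, choose an orthonormal basis of eigenvectors $k$ of $T$ in the first tensor factor. Each subspace $k\otimes\mathcal H^2\otimes\mathcal H^3$ reduces $\mathfrak M$ and $\mathfrak N$, which act there on $\mathcal H^2$ and $\mathcal H^3$ respectively. So the value of any strategy drawn from $\mathfrak M$ and $\mathfrak N$ is a convex combination of values of tensor strategies. Hence $\omega\le\omega^*(G)$. $\square$

### 4.3 From strategies to configurations

**Proposition 4.2.** *For every strategy of value $v$, there is a configuration with $\Theta=0$, $T=1$ and $\|\xi\|=1$ such that*
$$\mathcal D(f)\le-v+3\kappa .$$
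*For a tensor strategy, it can be taken to be a matrix configuration.*

*Proof:* Let $U_{i\alpha}=(E_{i\alpha}/n)^{1/2}$ and $\tilde U_{j\beta}=(F_{j\beta}/n)^{1/2}$, so that $\sum U_{i\alpha}^2=\sum\tilde U_{j\beta}^2=1$. Let $\{k_{i\alpha}\}$ be an orthonormal basis of $\mathbb C^{nm}$, and let $\mathcal H=\mathbb C^{nm}\otimes\mathbb C^{nm}\otimes\mathcal K$. The map
$$Jh=\sum k_{i\alpha}\otimes k_{j\beta}\otimes U_{i\alpha}\tilde U_{j\beta}h$$
is an isometry from $\mathcal K$ to $\mathcal H$. Put $\xi=J\zeta$, and define
$$A=\sum x_{i\alpha}\,k_{i\alpha}k_{i\alpha}^*\otimes1\otimes1,\qquad H=\frac1N\sum k_{i\alpha}k_{i'\alpha'}^*\otimes1\otimes U_{i\alpha}U_{i'\alpha'} .$$
Define $B$ and $K$ in the same way, using the second copy of $\mathbb C^{nm}$ and the operators $\tilde U_{j\beta}$.

Then $A,H$ commute with $B,K$, so with $\Theta=0$ and $T=1$ we have a configuration. If the strategy is a tensor strategy, regrouping the factors makes it a matrix configuration. The operators $NH$ and $NK$ are projections.

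A direct calculation gives $Nu_p=JS_p\zeta$, where
$$S_p=\frac1n\sum_{i,\alpha}a_p(x_{i\alpha})E_{i\alpha}.$$
For $p\le n$,
$$S_p-\gamma_p=\frac1n\sum_{i,\alpha}\big(a_p(x_{i\alpha})-a_p(x_i)\big)E_{i\alpha},$$
which has norm at most $m\delta$. So $\|Nu_p-\gamma_p\xi\|\le m\delta$, and likewise $\|Nv_p-\gamma_p\xi\|\le m\delta$. By Lemma 2.1(i) and (4.1),
$$\mathcal D(f_1)\le2nL(m\delta)^2\le\kappa .$$

Since $\|u_p\|,\|v_p\|\le1/N$ for all $p$, we have $\mathcal D(f_2)\le2R/N\le\kappa$. Finally, as $\Theta=0$, Lemma 2.1(ii) and (4.2) give
$$\mathcal D(f_3)=\frac1{n^2}\sum q(x_{i\alpha},x_{j\beta})\langle E_{i\alpha}F_{j\beta}\zeta,\zeta\rangle\le-v+\kappa.\qquad\square$$

*Proof of Theorem 1.4:* We have $\mathcal D(f+\lambda t^2)=\mathcal D(f)+\lambda\|\eta\|^2$ and $\varepsilon=6\kappa$.

If $\lambda\ge\omega^*(G)+\varepsilon$, this is non-negative for every matrix configuration, by Proposition 4.1. If $\lambda\le\omega^*(G)-\varepsilon$, choose a tensor strategy with value greater than $\omega^*(G)-3\kappa$. Proposition 4.2 then gives a matrix configuration, with $\Theta$ and $T$ scalars, for which $\mathcal D(f+\lambda t^2)<0$.

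This proves (i). The same argument, with arbitrary configurations and strategies, proves (ii). $\square$

## 5 Undecidability

We need the following theorem of Ji, Natarajan, Vidick, Wright and Yuen [12].

**Theorem 5.1** (MIP* = RE). *(i) There is an algorithm that assigns to each Turing machine a game $G$ such that $\omega^*(G)=1$ if the machine halts on the empty input, and $\omega^*(G)\le\frac12$ if it does not.*

*(ii) There is a game $G$ with $\omega^*(G)<\omega^{co}(G)$.*

Part (ii) is the negative solution of Tsirelson's problem, and hence of Connes' embedding problem [7].

Adding variables on which a function does not depend changes neither kind of convexity. So it is enough to prove Theorems 1.5 and 1.6 for $d=3$.

*Proof of Theorem 1.5:* Given a Turing machine, form the game in Theorem 5.1(i) and apply Theorem 1.4 with $\varepsilon=\frac14$. The function $f+\frac34t^2$ lies in $\mathcal R^3$ and is computable from the machine. It is operator convex if and only if the machine does not halt. The machines that do not halt are not recursively enumerable, so neither are the operator convex functions in $\mathcal R^3$. In particular, operator convexity is undecidable.

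For fixed $k$, the assertion that a given rational function satisfies (1.1) on all matrix frames with factors of dimension at most $k$ is a first-order statement about real numbers. It is therefore decidable [20]. A computable bound on the $k$ needed to detect failure would thus decide operator convexity. $\square$

The last paragraph also shows that the functions that are not operator convex are recursively enumerable. So deciding operator convexity is exactly as hard as the halting problem.

*Proof of Theorem 1.6:* Take $G$ as in Theorem 5.1(ii). Choose rational $\lambda$ and $\varepsilon>0$ with
$$\omega^*(G)+\varepsilon\le\lambda\le\omega^{co}(G)-\varepsilon .$$
By Theorem 1.4, the function $f+\lambda t^2$ is operator convex but not $W^*$-convex. $\square$

**Remark 5.2.** Our functions are finite sums $\sum_kc_k(t)\varphi_k(x)\psi_k(y)$, where the $c_k$ are polynomials of degree at most $2$. When convexity fails, it fails with $t$ a scalar. Identifying a tensor product with a space of matrices $X$, we see that it is undecidable whether a functional of Lieb's type,
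$$(t,A,B)\mapsto\sum_kc_k(t)\operatorname{tr}\big(X^*\varphi_k(A)X\psi_k(B)\big),$$
is jointly convex for all matrices $X$.

## 6 Polynomials

We return to $d$ variables. Given a frame, a $d$-tuple $S$ as in Definition 1.3, self-adjoint operators $\Delta^r\in\mathfrak A^r$ and a vector $\xi$, let $\mathcal D(f)$ be half the second derivative of $\langle f(S+s\Delta)\xi,\xi\rangle$ at $s=0$. Call a monomial *admissible* if its exponents are as in Theorem 1.7(iii).

*Proof of Theorem 1.7:* (iii) $\Rightarrow$ (ii). For an admissible monomial $f$, we claim that
$$2\,\mathcal D(f)=\sum_{r,r'}\big\langle(\partial_r\partial_{r'}f)(S)\,\Delta^r\xi,\Delta^{r'}\xi\big\rangle.\tag{6.1}$$

If $r\ne r'$ and neither variable is squared, or if $r=r'$, then $(\partial_r\partial_{r'}f)(S)$ commutes with $\Delta^r$ and $\Delta^{r'}$. The corresponding terms on the two sides then agree.

Suppose the $r$-th variable is squared and $r'\neq r$. Then $(\partial_r\partial_{r'}f)(S)=2S^rW$, where $W$ involves neither $S^r$ nor $S^{r'}$. The terms indexed by $(r,r')$ and $(r',r)$ add up to
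$$2\big\langle(S^r\Delta^r+\Delta^rS^r)\Delta^{r'}W\xi,\xi\big\rangle,$$
which is the corresponding term on the left. This proves the claim.

By linearity, (6.1) holds for every polynomial whose monomials are admissible. If the polynomial is convex, its Hessian is positive semi-definite on the joint spectrum of $S$. So the right-hand side of (6.1) is non-negative.

(ii) $\Rightarrow$ (i) is immediate.

(i) $\Rightarrow$ (iii). Taking all the variables to be scalars shows that $f$ is convex. Taking all but one to be scalars, Theorem 1.1 shows that $f$ has degree at most $2$ in each variable.

Now fix all but two variables at scalars. What remains is $c\,x^2y^2$ plus admissible monomials, and we must show that $c=0$. Let $k_1,k_2$ be the standard basis of $\mathbb C^2$, and let $X$ be the matrix that exchanges them. On $\mathbb C^2\otimes\mathbb C^2$, take
$$A=\tfrac12X\otimes1,\qquad B=\pm\tfrac12\,1\otimes X,\qquad\xi=k_1\otimes k_1+\epsilon\,k_2\otimes k_2,$$
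$$H=\epsilon^{-1}k_2k_2^*\otimes1,\qquad K=\epsilon^{-1}\,1\otimes k_2k_2^* .$$

Then $H\xi=K\xi=k_2\otimes k_2$. By (6.1), the admissible monomials contribute $O(1)$ as $\epsilon\to0$. On the other hand,
$$\begin{aligned}\mathcal D(x^2y^2)&=\|BH\xi\|^2+\|AK\xi\|^2+2\,\mathrm{Re}\,\langle AH\xi,BK\xi\rangle+2\,\mathrm{Re}\,\langle HK\xi,AB\xi\rangle\\&=\pm\frac1{2\epsilon}+O(1).\end{aligned}$$
Both signs occur, so $c=0$. As the fixed scalars were arbitrary, $\partial_r^2\partial_{r'}^2f=0$ whenever $r\ne r'$. $\square$

We end with three questions.

- Do Theorems 1.5 and 1.6 hold for $d=2$? Step 3 of Proposition 4.1 uses a perturbation $T$ that commutes with the operators of both players, and we do not know how to dispense with it.
- If the denominator and the degree are fixed, is the cone of operator convex rational functions semialgebraic?
- Does Theorem 1.5 hold for functions on a positive orthant that are homogeneous of degree one?
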